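\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}

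\title{Undecidability of algebraic extensions of local fields\\ and of perfect henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every countable graph is interpreted, by one fixed list of formulas, in some algebraic extension of $\bQ_p$, and also in some perfect henselian field of characteristic $p$ with algebraically closed residue field and divisible value group. The graph is read off from the almost \'etale extensions of the field, whose Galois group we show can be any countably based pro-$p$ group.

There are two consequences. The first order theory of the algebraic extensions of any non-archimedean local field is hereditarily undecidable. Kuhlmann's decidability theorem for tame fields does not extend to perfect henselian fields, nor to deeply ramified ones.
\end{abstract}

\tableofcontents

\section{Introduction}

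Let $K$ be a henselian valued field. Attached to $K$ are two simpler structures, its residue field and its value group, and one would like to reduce first order questions about $K$ to questions about them. Ax and Kochen \cite{AK} and Ershov \cite{Er} used such a reduction to prove that $\bQ_p$ is decidable. Kuhlmann \cite{Ku1} proved that a tame field of characteristic $p$, that is, a perfect henselian defectless one, is decidable whenever its residue field and value group are.

For infinite algebraic extensions of $\bQ_p$ the analogous statement fails by a counting argument: uncountably many theories share the same residue field and value group (cf.\ \cite{Ka2}). Counting says nothing, however, about the sentences that hold in \emph{all} algebraic extensions. For example, there are uncountably many theories of pseudofinite fields, and yet their common theory is decidable \cite{Ax}.

This paper addresses two questions. Is the common theory of the algebraic extensions of $\bQ_p$ decidable? Does Kuhlmann's theorem survive if the word ``defectless'' is removed? We answer both in the negative. In each case we construct a single field of the given kind that interprets arithmetic, so that no class containing this field has a decidable theory.

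\subsection{Formulation of the main results}

Fix a prime $p$. A \emph{local field} is a finite extension of $\bQ_p$ or of $\bF_p((t))$. For a henselian field $(K,v)$, we write $\cO_K$ for the valuation ring, $\fm_K$ for its maximal ideal, and $K^{\rm tame}$ for the maximal tame extension of $K$. Graphs are non-empty, undirected and without loops, and countable sets may be finite.

\begin{definition}\label{def:classes} We consider two kinds of classes of valued fields.
\begin{enumerate}
\item Let $B$ be a tame algebraic extension of a local field, with infinite ramification index. Then $\mathcal{A}_B$ is the class of separable algebraic extensions of $B$ that have the same residue field as $B$ and value group $v(B^\times)[1/p]$.
\item $\mathcal{P}$ is the class of perfect henselian valued fields of characteristic $p$ with algebraically closed residue field and non-zero divisible value group.
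\end{enumerate}
\end{definition}

Our main result is that each of these classes contains copies of all countable graphs.

\begin{introtheorem}[See \S\ref{sec:graphs}]\label{thm:graph}
There is an interpretation $\cI$, given by parameter-free formulas in the language of valued fields that depend only on $p$, with the following property. Let $\mathcal{C}$ be $\mathcal{P}$ or one of the classes $\mathcal{A}_B$. Then for every countable graph $X$ there is $K\in\mathcal{C}$ such that $\cI(K)\cong X$.
\end{introtheorem}

The source of these graphs is a theorem in Galois theory, about the following class of extensions.

\begin{definition}[cf.\ \cite{Ta,GR}]\label{def:ae}
A finite separable extension $L$ of a henselian field $K$ is \emph{almost \'etale} if $\fm_K\subset\Tr_{L/K}(\cO_L)$.
\end{definition}

\begin{introtheorem}[See \S\ref{sec:galois}]\label{thm:galois}
Let $\mathcal{C}$ be $\mathcal{P}$ or one of the classes $\mathcal{A}_B$, and let $\Gamma$ be a non-trivial countably based pro-$p$ group. Then there are $K\in\mathcal{C}$ and a Galois extension $\Omega/K$ such that
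\begin{enumerate}
\item $\Gal(\Omega/K)\cong\Gamma$ and $\Omega\cap K^{\rm tame}=K$;
\item a finite separable extension of $K$ is almost \'etale if and only if it is contained in $\Omega K^{\rm tame}$.
\end{enumerate}
\end{introtheorem}

\subsection{Applications}

By a theory we mean a deductively closed set of sentences. A theory is \emph{hereditarily undecidable} if every theory contained in it, in the same language, is undecidable.

\begin{introcorollary}\label{cor:local}
Every local field $F$ has a totally ramified separable algebraic extension that interprets $(\bN,+,\cdot)$ as a pure field. The common theory of the algebraic extensions of $F$, in the language of rings, is hereditarily undecidable.
\end{introcorollary}

\begin{proof}
Let $\pi$ be a uniformizer of $F$, with $v(\pi)=1$, and let $\ell,r$ be distinct primes different from $p$. Obtain $B$ from $F$ by adjoining a compatible system of $\ell^n$-th roots of $\pi$. Some countable graph interprets $(\bN,+,\cdot)$, by \cite[\S5.5]{Ho}. Hence, by Theorem \ref{thm:graph}, so does some valued field $K\in\mathcal{A}_B$.

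The value group of $K$ is $\bZ[1/p\ell]$, so $v(\pi x^r)$ is not divisible by $r$ for any $x\in K^\times$. By Hensel's lemma,
\[
J:=\{x\in K : 1+\pi x^r\text{ is an $r$-th power}\}=\{x\in K: v(x)>-1/r\}.
\]
The value group is dense in $\mathbb{R}$, so $\cO_K=\{y: yJ\subset J\}$. Thus the pure field $K$ interprets $(\bN,+,\cdot)$ with the parameter $\pi$. For $F=\bQ_p$ we take $\pi=p$ and need no parameter.

For a sentence $\varphi$ of arithmetic, let $\varphi^*(z)$ be its translation, with a variable $z$ in place of $\pi$. Let $\theta(z)$ say that the interpreting formulas define a model of Robinson's finitely axiomatized theory $Q$. For any theory $S$ true in $K$, the sentences $\varphi$ for which $\forall z\,(\theta(z)\to\varphi^*(z))$ lies in $S$ form a consistent theory containing $Q$. Such a theory is undecidable \cite{TMR}, so $S$ is undecidable.
\end{proof}

In \cite[Open problems 5 and 7]{Ku2}, Kuhlmann asks what can be said about the model theory of deeply ramified fields relative to their value groups and residue fields. He also asks whether perfect henselian fields of positive characteristic satisfy, under mild additional conditions, theorems like those for tame fields. The fields in $\mathcal{P}$ are deeply ramified \cite[\S6]{Ku2}. Their residue fields and value groups are decidable, and the tame ones among them are algebraically closed. The next corollary therefore shows that relative decidability fails for both classes, and that no restriction on the theories of the residue field and value group that allows algebraically closed valued fields can restore it.

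\begin{introcorollary}\label{cor:perfect}
Some valued field in $\mathcal{P}$ interprets $(\bN,+,\cdot)$. The theory of $\mathcal{P}$, in the language of valued fields, is hereditarily undecidable.
\end{introcorollary}

\begin{proof}
Apply Theorem \ref{thm:graph} to a countable graph that interprets $(\bN,+,\cdot)$, and repeat the last paragraph of the preceding proof.
\end{proof}

Adding the absolute Galois group to the list of invariants does not help; see Remark \ref{rem:free}.

\subsection{Sketch of the proof of the main results}

For Theorem \ref{thm:galois} we measure the ramification of $L/K$ by a real number $\delta(L/K)$ that vanishes exactly when $L/K$ is almost \'etale. Over a local field, $\delta$ is a limit of valuations of differents. For $\mathcal{P}$ we use a valuation of infinite rank, and $\delta$ records the coarsenings at which $L/K$ ramifies. Suppose for simplicity that $\Gamma$ is finite and that the base field $B$ has no proper tame extensions.

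\begin{enumerate}[{Step} 1.]
\item The field $B$ has $\Gamma$-extensions $E_1,E_2,\dots$ for which $\delta(E_n/B)$ tends to zero as fast as we wish.
\item If the convergence is fast enough, the $E_n$ are linearly disjoint, and their compositum $\Omega$ has no proper almost \'etale extension.
\item Let $K\subset\Omega$ be the field fixed by the diagonal subgroup of $\Gamma\times\Gamma\times\cdots$. Over $K$, all the $E_n$ become the same extension $\Omega$. So $\delta(\Omega/K)\le\delta(E_n/B)$ for every $n$, and $\Omega/K$ is almost \'etale. By Step 2 it is the largest such extension.
\end{enumerate}

To obtain Theorem \ref{thm:graph}, we encode a graph in the non-abelian quotients of order $p^3$ of a pro-$p$ group. Extensions of bounded degree are parametrized by polynomials, and Definition \ref{def:ae} is a first order condition on their coefficients. Hence these quotients are visible in the first order theory of $K$.

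\subsection{Earlier work and scope}

Encoding graphs in Galois groups to prove undecidability is an idea of Cherlin, van den Dries and Macintyre \cite{CDM} and of Ershov, who applied it to PAC fields. Our group is a profinite variant of Mekler's construction \cite{Me}. The trace condition and the limit of differents come from Tate \cite{Ta} and Coates--Greenberg \cite{CG}. In degree $p$, the trace condition is closely related to the independent defect studied by Kuhlmann and Rzepka \cite{KR}. Passing to the fixed field of a diagonal subgroup is the classical field crossing argument \cite{FJ}. Positive results for a class of fields with defect, relative to the ring $\cO_K/\pi\cO_K$ instead of the residue field, were proved by Jahnke and Kartas \cite{JK}.

Corollary \ref{cor:local} concerns the infinite-degree counterpart of a question of Derakhshan and Macintyre \cite{DM}, on the common theory of the \emph{finite} extensions of $\bQ_p$. Kartas \cite{Ka1} proved an undecidability result for those fields in a language with a cross-section. We do not settle the question of \cite{DM}, nor the decidability of $\bF_p((t))$. The fields we construct in $\mathcal{P}$ have infinite rank, so Corollary \ref{cor:perfect} says nothing about the perfect hull of $\bF_p((t))$, and it leaves room for positive answers to Kuhlmann's problems under conditions of other kinds.

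\section{Fields with prescribed almost \'etale extensions (Proof of Theorem \ref{thm:galois})}\label{sec:galois}

To treat the two kinds of classes together, we isolate the properties of ramification that we use.

\begin{definition}\label{def:gauge}
Let $B$ be a field with only countably many finite extensions inside its separable closure $B^{\rm sep}$, and let $T\subset B^{\rm sep}$ be a Galois extension of $B$. A \emph{gauge} for $(B,T)$ assigns a real number $\delta(L/K)\ge0$ to each pair of fields $B\subset K\subset L\subset B^{\rm sep}$ with $[L:K]<\infty$, subject to the following conditions.
\begin{enumerate}[label={\rm(G\arabic*)}]
\item\label{G1} If $K\subset L\subset M$, then $\delta(L/K)\le\delta(M/K)\le\delta(M/L)+\delta(L/K)$.
\item\label{G2} If $K\subset K'$, then $\delta(LK'/K')\le\delta(L/K)$.
\item\label{G3} If $K$ is the union of an increasing sequence of fields $K_j\supset B$, and $a\in B^{\rm sep}$, then $\delta(K(a)/K)=\lim_j\delta(K_j(a)/K_j)$.
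\item\label{G4} If $L\subset T$ is finite over $B$, then $\delta(L/B)=0$. If $T\subset K\subsetneq L$ and $[L:T]<\infty$, then $\delta(L/K)>0$.
\item\label{G5} For every finite $p$-group $G$ and every $\varepsilon>0$, there is a Galois extension $E/B$ with group $G$ such that $E\cap T=B$ and $\delta(E/B)<\varepsilon$.
\end{enumerate}
If $B$ is henselian, we call the gauge \emph{exact} when the extensions $L/K$ with $\delta(L/K)=0$ are precisely the almost \'etale ones.
\end{definition}

Theorem \ref{thm:galois} rests on three propositions.

\begin{proposition}\label{prop:diag}
Let $\delta$ be a gauge for $(B,T)$, and let $\Gamma$ be a non-trivial countably based pro-$p$ group. Then there are fields $B\subset K\subset\Omega\subset B^{\rm sep}$ such that
\begin{enumerate}
\item $\Omega/B$ is Galois with pro-$p$ Galois group, $\Omega\cap T=B$, and $[K:B]=\infty$;
\item $\Gal(\Omega/K)\cong\Gamma$;
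\item for $L/K$ finite, $\delta(L/K)=0$ if and only if $L\subset\Omega T$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:local}
Let $B$ be a tame algebraic extension of a local field $F$, with infinite ramification index. Then $(B,F^{\rm tame})$ has an exact gauge.
\end{proposition}

\begin{proposition}\label{prop:perfect}
There is a countable field $T\in\mathcal{P}$ such that $(T,T)$ has an exact gauge.
\end{proposition}

These are proved in \S\ref{sec:diag}, \S\ref{sec:local} and \S\ref{sec:perfect}. Granting them, the theorem follows quickly.

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Suppose $\mathcal{C}=\mathcal{P}$. Apply Proposition \ref{prop:diag} to the gauge of Proposition \ref{prop:perfect}. This suffices, because $\mathcal{P}$ is closed under algebraic extensions and its members have no proper tame extensions.

Suppose $\mathcal{C}=\mathcal{A}_B$, with $B$ tame over $F$, and normalize $v(F^\times)=\bZ$. Put $T=F^{\rm tame}$ and apply Proposition \ref{prop:diag} to the gauge of Proposition \ref{prop:local}. Since $K^{\rm tame}=KT$, and $\Omega$ and $T$ are linearly disjoint over $B$, it remains only to see that $K\in\mathcal{A}_B$.

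As $K\cap T=B$, the fields $K$ and $B$ contain the same unramified extensions of $F$, so their residue fields agree. Every element of $K$ has $p$-power degree over $B$, and taking norms gives $v(K^\times)\subset v(B^\times)[1/p]$. Finally, $[KT:T]=\infty$, so the degrees $[F'T:T]$ are unbounded as $F'$ ranges over the finite extensions of $F$ in $K$. This degree is the $p$-part of the ramification index of $F'/F$. Hence $v(K^\times)$ contains $\bZ[1/p]+v(B^\times)=v(B^\times)[1/p]$.
\end{proof}

\subsection{The diagonal construction}\label{sec:diag}

\begin{proof}[Proof of Proposition \ref{prop:diag}]
Write $\Gamma=\varprojlim\Gamma_n$, where the $\Gamma_n$, $n\ge1$, are non-trivial finite $p$-groups and the transition maps are onto. Choose $a_1,a_2,\ldots\in B^{\rm sep}$ so that every finite separable extension of $B$ is some $B(a_n)$.

We define fields $E_n,T_n$ and positive numbers $\eta_n$ recursively, starting from $T_0=T$ and $\eta_0=1$. For $n\ge1$, use \ref{G5} to choose a Galois extension $E_n/B$ with group $\Gamma_n$ such that
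\[
E_n\cap T=B,\qquad \delta(E_n/B)<2^{-n}\eta_{n-1}.
\]
Put $T_n=T_{n-1}E_n$. This is a finite Galois extension of $T$. By \ref{G4} we can choose $0<\eta_n\le\eta_{n-1}$ such that
\begin{align}
\eta_n&\le\delta(M/T)&&\text{for each of the finitely many fields } T\subsetneq M\subset T_n,\label{eq:sub}\\
\eta_n&\le\delta(T_n(a_n)/T_n)&&\text{if } a_n\notin T_n.\label{eq:new}
\end{align}
Let $\Omega$ be the compositum of all the $E_n$, and put $T_\infty=\Omega T=\bigcup T_n$.

\begin{enumerate}[{Step} 1.]
\item \emph{We have $\Gal(\Omega/B)=\prod\Gamma_n$ and $\Omega\cap T=B$.}

Let $M=E_{n+1}T\cap T_n$. By \ref{G1} and \ref{G2},
\[
\delta(M/T)\le\delta(E_{n+1}T/T)\le\delta(E_{n+1}/B)<\eta_n,
\]
so $M=T$ by \eqref{eq:sub}. Therefore the composition of the injective restriction maps
\[
\Gal(T_\infty/T)\to\Gal(\Omega/B)\to\prod\Gamma_n
\]
is onto. Both maps are then isomorphisms, which proves the claim.

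\item \emph{Every finite separable extension $L\supsetneq T_\infty$ has $\delta(L/T_\infty)>0$.}

We have $L=T_\infty(a_n)$ for some $n$, and $a_n\notin T_n$. For $m>n$, \ref{G1} and \ref{G2} give
\[
\delta(T_m/T_n)\le\sum_{j=n+1}^m\delta(E_j/B)\le\sum_{j>n}2^{-j}\eta_n\le\eta_n/2 .
\]
Combining this with \eqref{eq:new} and \ref{G1}, we get
\[
\eta_n\le\delta(T_n(a_n)/T_n)\le\delta(T_m(a_n)/T_n)\le\delta(T_m(a_n)/T_m)+\eta_n/2 .
\]
Letting $m\to\infty$ and using \ref{G3}, we find $\delta(L/T_\infty)\ge\eta_n/2$.

\item \emph{Construction of $K$.}

View $\Gamma$ as the closed subgroup of compatible sequences in $\prod\Gamma_n$, and let $K\subset\Omega$ be its fixed field. The image of $\Gamma$ in $\Gamma_1\times\dots\times\Gamma_n$ has index $|\Gamma_1|\cdots|\Gamma_{n-1}|$, so $[K:B]=\infty$. This gives the first two assertions.

The field $KE_n$ is the fixed field of the kernel of $\Gamma\to\Gamma_n$. Hence $KE_n\subset KE_m$ for $m\ge n$, and
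\[
\delta(KE_n/K)\le\delta(KE_m/K)\le\delta(E_m/B)<2^{-m}.
\]
Thus $\delta(KE_n/K)=0$. A finite extension $L\subset\Omega T$ of $K$ lies in $KE_nT'$ for some $n$ and some $T'\subset T$ finite over $B$. By \ref{G1}, \ref{G2} and \ref{G4},
\[
\delta(L/K)\le\delta(KE_n/K)+\delta(T'/B)=0.
\]
Conversely, if $\delta(L/K)=0$, then $\delta(LT_\infty/T_\infty)=0$ by \ref{G2}, and Step 2 gives $L\subset T_\infty$.\qedhere
\end{enumerate}
\end{proof}

\subsection{A gauge over a local field}\label{sec:local}

Let $F$ and $B$ be as in Proposition \ref{prop:local}, put $T=F^{\rm tame}$, and normalize $v(F^\times)=\bZ$. All extensions of $F$ are taken inside $F^{\rm sep}$. Since $F$ has a countable dense subfield, Krasner's lemma shows that it has only countably many finite extensions there. The same is then true of $B$.

\begin{notation}\label{not:d}
For finite extensions $F\subset F'\subset L'$, let $e(F')$ be the ramification index of $F'/F$, and let $d(L'/F')$ be the value of $v$ on a generator of the different of $L'/F'$. For $B\subset K$ and $L=K(a)$, put
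\[
\delta(L/K)=\inf_{F'}\ d(F'(a)/F'),
\]
where $F'$ ranges over the finite extensions of $F$ contained in $K$.
\end{notation}

By Lemma \ref{lem:different}\eqref{d:base}, the infimum is a limit over the directed set of fields $F'$. It does not depend on $a$, because $K(a)=K(a')$ implies $F'(a)=F'(a')$ for all large $F'$.

The extensions required by \ref{G5} are imported from characteristic $p$.

\begin{lemma}\label{lem:small}
The function $\delta$ satisfies \ref{G5}.
\end{lemma}

\begin{proof}
Let $G$ be a finite $p$-group. By Theorem \ref{thm:witt} applied to $G\times G$, the field $\bF_p((t))$ has two linearly disjoint Galois extensions with group $G$. They cannot both contain the unramified extension of degree $p$, so one of them is totally ramified. Fix it. Let $n_0$ be the exponent of its different, and choose $u\ge1$ such that the upper ramification group $G^u$ is trivial. Extending constants gives a $G$-extension of $\bF_q((t))$ with the same ramification filtration, for every power $q$ of $p$.

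Choose $F'\subset B$ finite over $F$ with $e:=e(F')>\max(u,n_0/\varepsilon)$, and let $\bF_q$ be its residue field. Since $p\in\fm_F\cO_{F'}=\fm_{F'}^e$, we have $\cO_{F'}/\fm_{F'}^e\cong\bF_q[t]/(t^e)$. By Theorem \ref{thm:deligne}, $F'$ has a Galois extension $E'$ with group $G$ and with the same ramification filtration. In particular $E'/F'$ is totally ramified. The filtration determines the exponent of the different \cite[IV, \S\S1 and 3]{Se1}, so
\[
d(E'/F')=\frac{n_0}{|G|\,e}<\varepsilon .
\]
A totally ramified Galois $p$-extension of $F'$ is linearly disjoint from $T$ over $F'$. Hence $E=E'B$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Conditions \ref{G2} and \ref{G3} are immediate from the definition of $\delta$ as an infimum, and \ref{G5} is Lemma \ref{lem:small}.

For \ref{G1}, let $L=K(a)$ and $M=L(b)$. The fields $F'(a)$, with $F'\subset K$ finite over $F$, are cofinal among the finite extensions of $F$ in $L$. So Lemma \ref{lem:different}\eqref{d:tower}, applied to $F'\subset F'(a)\subset F'(a,b)$, gives in the limit $\delta(M/K)=\delta(M/L)+\delta(L/K)$.

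For \ref{G4}, put
\[
s(L'/F')=d(L'/F')-\frac1{e(F')}+\frac1{e(L')} .
\]
By Lemma \ref{lem:different}, $s$ is additive in towers, satisfies $0\le s\le d$, and vanishes exactly on tame extensions. If $a\in T$, then $d(F'(a)/F')<1/e(F')$ for all $F'$. Since $e(F')$ is unbounded for $F'\subset B$, we get $\delta(B(a)/B)=0$.

Next let $K=F_0T$ with $F_0/F$ finite, and let $a\notin K$. As $K=F_0^{\rm tame}$, the extension $F_0(a)/F_0$ is not tame. For $F_0\subset F'\subset K$ with $F'/F$ finite, both $F'/F_0$ and $F'(a)/F_0(a)$ are tame. Therefore
\[
d(F'(a)/F')\ge s(F'(a)/F')=s(F_0(a)/F_0)>0,
\]
and $\delta(K(a)/K)>0$. This proves \ref{G4}.

It remains to prove exactness. Let $L=K(a)$. For large $F'\subset K$ we have $[F'(a):F']=[L:K]$, and $\Tr_{L/K}(\cO_L)$ is the directed union of the sets $\Tr_{F'(a)/F'}(\cO_{F'(a)})$. Since $e(F')\to\infty$, Lemma \ref{lem:different}\eqref{d:trace} gives
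\[
\delta(L/K)=\inf\{v(\Tr_{L/K}x):x\in\cO_L\}.
\]
The value group of $K$ is dense in $\mathbb{R}$, so the right hand side is zero if and only if the ideal $\Tr_{L/K}(\cO_L)$ contains $\fm_K$.
\end{proof}

\subsection{A gauge over a perfect field}\label{sec:perfect}

We use the ramification theory of general valuations, as in \cite[Chapter 5]{EP}.

\begin{notation}
Let $k=\overline{\bF}_p$ and $R=k(t_1,t_2,\dots)$. Order $\Lambda=\bigoplus_{n\ge1}\bQ\gamma_n$ so that $\gamma_n>N\gamma_{n+1}>0$ for all positive integers $n,N$. Let $v$ be the monomial valuation on $R$ with $v(t_n)=\gamma_n$, and extend it to an algebraic closure $\overline R$. The extension has value group $\Lambda$ and residue field $k$. Put
\[
P=\{\sigma\in\Aut(\overline R/R): v(\sigma x-x)>v(x)\text{ for all }x\ne0\},\qquad T=\overline R^{\,P}.
\]
\end{notation}

The group $P$ is the absolute ramification group of $v$, so it is pro-$p$. The field $T$ is the perfect hull of the absolute ramification field $T\cap R^{\rm sep}$. The latter is henselian, with value group $\bigoplus\bZ_{(p)}\gamma_n$. Hence $T$ is a countable member of $\mathcal{P}$, with value group $\Lambda$.

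\begin{notation}
For $n\ge1$, let $\Lambda_n=\bigoplus_{i>n}\bQ\gamma_i$. This is a convex subgroup of $\Lambda$. Let $w_n$ be the coarsening of $v$ with values in $\Lambda/\Lambda_n$, and let $I_n\subset P$ be the subgroup acting trivially on the residue field of $(\overline R,w_n)$. For $T\subset K\subset\overline R$, write $G_K=\Gal(\overline R/K)$.
\end{notation}

The $I_n$ form an increasing sequence of closed normal subgroups of $P$. Each $w_n$ is henselian on every $K\supset T$, and a finite extension $L/K$ is unramified for $w_n$ exactly when $I_n\cap G_K\subset G_L$.

The next lemma will give the positivity in \ref{G4}.

\begin{lemma}\label{lem:dense}
The subgroup $\bigcup I_n$ is dense in $P$.
\end{lemma}

\begin{proof}
Let $R_n$ and $S_n$ be the algebraic closures in $\overline R$ of $k(t_1,\dots,t_n)$ and of $k(t_{n+1},t_{n+2},\dots)$. Since $\overline R=\bigcup R_n$, it suffices to find, for each $\sigma\in P$ and each $n$, an element $\tau\in I_n$ that agrees with $\sigma$ on $R_n$.

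The fields $R_n$ and $S_n$ are algebraically independent over the algebraically closed field $k$, hence linearly disjoint. So there is an automorphism $\tau$ of $R_nS_n$ that equals $\sigma$ on $R_n$ and is the identity on $S_n$. It fixes $R$. We claim that
\begin{equation}\label{eq:wild}
v(\tau(x)/x-1)>0
\end{equation}
for all non-zero $x\in R_nS_n$. The elements satisfying \eqref{eq:wild} form a multiplicative group, so we may assume that $x=\sum a_ib_i$ with $a_i\in R_n$ and $b_i\in S_n$. Because $(S_n,v)$ has residue field $k$, every finite-dimensional $k$-subspace of $S_n$ has a basis whose members have distinct values. We may therefore assume that the $v(b_i)$ are distinct and that all $a_i$ are non-zero. Since $v(R_n^\times)\cap v(S_n^\times)=0$, the values $v(a_ib_i)$ are distinct, and $v(x)$ is their minimum. Now $\tau x-x=\sum(\sigma a_i-a_i)b_i$ and $v(\sigma a_i-a_i)>v(a_i)$, which proves the claim.

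In particular $\tau$ preserves $v$. All extensions of a valuation to the algebraic closure are conjugate, so $\tau$ extends to an automorphism of $\overline R$ preserving $v$. The fields $\overline R$ and $R_nS_n$ have the same value group and residue field. So every non-zero element of $\overline R$ has the form $x(1+y)$ with $x\in R_nS_n$ and $v(y)>0$, and \eqref{eq:wild} holds on all of $\overline R^{\times}$. Thus $\tau\in P$.

Finally, $w_n$ is trivial on $S_n$ and has residue field $k(t_{n+1},t_{n+2},\dots)$ on $R$. Hence $S_n$ maps onto the residue field of $(\overline R,w_n)$. As $\tau$ fixes $S_n$, it lies in $I_n$.
\end{proof}

Ramification for the valuations $w_n$ is detected by the trace.

\begin{lemma}\label{lem:trace}
Let $T\subset K\subset L\subset\overline R$ with $L/K$ finite. Then $L/K$ is almost \'etale if and only if it is unramified for every $w_n$.
\end{lemma}

\begin{proof}
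Let $\fp_n=\{x\in K:w_n(x)>0\}$. Then $\fp_n\subsetneq\fm_K$, and $\bigcup\fp_n=\fm_K$ because $\bigcap\Lambda_n=0$. The ideals of $\cO_K$ are totally ordered. So $L/K$ is almost \'etale if and only if $\Tr_{L/K}(\cO_L)\not\subset\fp_n$ for every $n$.

Fix $n$, and let $A$ and $A'$ be the valuation rings of $w_n$ in $K$ and $L$. They are the localizations of $\cO_K$ and $\cO_L$ at $\cO_K\smallsetminus\fp_n$. Hence $\Tr_{L/K}(\cO_L)\not\subset\fp_n$ if and only if $\Tr_{L/K}(A')=A$.

If $L/K$ is unramified for $w_n$, the trace $A'\to A$ reduces to the trace of a separable extension of residue fields, so it is onto. Otherwise the normal subgroup $I_n\cap G_K$ of $G_K$ has no fixed point on $G_K/G_L$. It is a pro-$p$ group, so all its orbits have size divisible by $p$. For $x\in A'$, the terms of $\Tr_{L/K}x=\sum_{\sigma\in G_K/G_L}\sigma x$ that belong to one orbit have the same residue for $w_n$. Therefore $w_n(\Tr_{L/K}x)>0$, and the trace is not onto.
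\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perfect}]
Put $\delta(L/K)=1/n$ if $n$ is the least index for which $L/K$ is ramified for $w_n$, and $\delta(L/K)=0$ if there is no such index. Thus $\delta(L/K)<1/n$ if and only if $I_n\cap G_K\subset G_L$. Exactness is Lemma \ref{lem:trace}.

This description gives \ref{G2}, and also $\delta(M/K)=\max(\delta(M/L),\delta(L/K))$, which implies \ref{G1}. In the situation of \ref{G3}, the compact groups $I_n\cap G_{K_j}$ decrease to $I_n\cap G_K$. The stabilizer of $a$ is open. So it contains $I_n\cap G_K$ if and only if it contains $I_n\cap G_{K_j}$ for large $j$, and \ref{G3} follows.

The first half of \ref{G4} is trivial, since $B=T$. If $T\subset K\subsetneq L$ and $[L:T]<\infty$, then $G_K\smallsetminus G_L$ is a non-empty open subset of $P$. By Lemma \ref{lem:dense} it meets some $I_n$, so $\delta(L/K)>0$.

For \ref{G5}, choose $n$ with $1/n\le\varepsilon$, and let $\kappa$ be the residue field of $(T,w_n)$. For $c\in k^\times$, a root $y$ of $y^p-y=c/t_{n+1}$ is separable over $R$ and has value $-\gamma_{n+1}/p$. This value is not attained on $T\cap R^{\rm sep}$, so $y\notin T$. Now $w_n(c/t_{n+1})=0$, so by Hensel's lemma the residue of $c/t_{n+1}$ is not of the form $y^p-y$ with $y\in\kappa$. Hence the infinite group $k$ embeds in $\kappa/\{y^p-y:y\in\kappa\}$. By Theorem \ref{thm:witt}, every finite $p$-group $G$ is a Galois group over $\kappa$. The corresponding extension $E/T$, unramified for $w_n$, has group $G$ and $\delta(E/T)<1/n$.
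\end{proof}

\section{Graphs from almost \'etale extensions (Proof of Theorem \ref{thm:graph})}\label{sec:graphs}

\subsection{The group of a graph}

Call a graph \emph{sparse} if it has no cycles of length $3$ or $4$ and all its vertices have degree at least $2$. The following lemma lets us restrict attention to such graphs.

\begin{lemma}\label{lem:sparse}
For every countable graph $X$ there is a countable sparse graph $Y$ from which $X$ is recovered as follows. The vertices of $X$ are the vertices of $Y$ of degree at least $3$. Two distinct such vertices are adjacent in $X$ if and only if they have a common neighbor in $Y$.
\end{lemma}

\begin{proof}
Subdivide each edge of $X$ once. Then attach to each original vertex two new cycles of length $5$ that meet each other, and the rest of the graph, only in that vertex.
\end{proof}

\begin{notation}
Let $Y$ be a sparse graph with vertex set $I\subset\bN$, and let $J$ be its set of edges, written as pairs $ij$ with $i<j$. Let $\Gamma_Y$ be the product space $\bF_p^I\times\bF_p^J$ with the multiplication
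\[
(x,z)(x',z')=\big(x+x',\ z+z'+(x_ix'_j)_{ij\in J}\big).
\]
Let $V$ be the space of continuous homomorphisms $\Gamma_Y\to\bF_p$.
\end{notation}

The group $\Gamma_Y$ is a non-trivial countably based pro-$p$ group. The commutator of $(x,z)$ and $(x',z')$ is $\big(0,(x_ix'_j-x_jx'_i)_{ij}\big)$. So the closure of the commutator subgroup is $Z=0\times\bF_p^J$, and the coordinate functions $x_i$ form a basis of $V$.

Recall that if $H$ is a non-abelian group of order $p^3$, then its center equals $[H,H]$ and has order $p$, and $H/[H,H]\cong\bF_p^2$.

\begin{definition}
A plane in $V$ is \emph{special} if it consists of the characters that factor through some continuous surjection from $\Gamma_Y$ onto a non-abelian group of order $p^3$.
\end{definition}

\begin{lemma}\label{lem:planes}
Every special plane has the form $\langle x_i,s\rangle$, where $s$ is a linear combination of the $x_j$ with $j$ adjacent to $i$. For $i\ne j$, the plane $\langle x_i,x_j\rangle$ is special if and only if $i$ and $j$ are adjacent.
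\end{lemma}

\begin{proof}
Let $W$ be the special plane given by $\phi:\Gamma_Y\to H$. Then $\phi(Z)=[H,H]\cong\bF_p$, and by continuity $\phi|_Z$ is a non-zero finite linear combination $\sum c_{ij}z_{ij}$. The commutator pairing of $H$ pulls back to
\[
\omega=\sum_{ij\in J}c_{ij}\,x_i\wedge x_j .
\]
That pairing factors through $H/[H,H]$, so $\omega=u\wedge u'$ for some basis $u,u'$ of $W$. Extend $(c_{ij})$ to an alternating matrix that vanishes on non-adjacent pairs. Since $\omega$ is decomposable, the Pl\"ucker relations
\[
c_{ij}c_{kl}-c_{ik}c_{jl}+c_{il}c_{jk}=0
\]
hold. If two disjoint edges $ij$ and $kl$ had non-zero coefficients, then $c_{ik}c_{jl}$ or $c_{il}c_{jk}$ would be non-zero, and $Y$ would contain a cycle of length $4$. So the edges with non-zero coefficients meet pairwise. As $Y$ has no triangles, they all contain one vertex $i$. Hence $\omega=x_i\wedge s$ with $s$ as in the statement, and $W=\langle x_i,s\rangle$.

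If $W=\langle x_i,x_j\rangle$, then $\omega$ is a non-zero multiple of $x_i\wedge x_j$, so $i$ and $j$ are adjacent. Conversely, for an edge $ij$ the map $(x,z)\mapsto(x_i,x_j,z_{ij})$ is a surjection onto the Heisenberg group over $\bF_p$, and its plane is $\langle x_i,x_j\rangle$.
\end{proof}

\begin{corollary}\label{cor:lines}
A line in $V$ lies in two different special planes if and only if it is one of the lines $\langle x_i\rangle$.
\end{corollary}

\begin{proof}
Each vertex has two neighbors, so each $x_i$ lies in two special planes. Now let $u\in V$ have support $S\subset I$ with $|S|\ge2$. Write $N[i]$ for the set consisting of $i$ and its neighbors. By Lemma \ref{lem:planes}, a special plane containing $u$ equals $\langle x_i,u\rangle$ for some $i$ with $S\subset N[i]$. Suppose that $S\subset N[i]\cap N[j]$ with $i\ne j$. If $i$ and $j$ are not adjacent, then two elements of $S$ form a cycle of length $4$ with them, which is excluded. So they are adjacent, and the absence of triangles forces $S=\{i,j\}$. In that case $\langle x_i,u\rangle=\langle x_j,u\rangle$. Thus $u$ lies in at most one special plane.
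\end{proof}

\subsection{The interpretation}

\begin{definition}\label{def:YK}
Let $K$ be a henselian valued field.
\begin{enumerate}
\item An extension $M/K$ is \emph{special} if it is almost \'etale and Galois, with non-abelian Galois group of order $p^3$.
\item A \emph{vertex} is a Galois extension $L/K$ of degree $p$ that is contained in two special extensions $M,M'$ such that some Galois extension of $K$ of degree $p$ is contained in $M$ but not in $M'$.
\item Two distinct vertices are \emph{adjacent} if some special extension contains both.
\end{enumerate}
We write $Y(K)$ for the set of vertices with this adjacency relation.
\end{definition}

\begin{lemma}\label{lem:definable}
$Y(K)$ is interpreted in $K$ by parameter-free formulas in the language of valued fields that depend only on $p$.
\end{lemma}

\begin{proof}
Code a separable extension of degree $n$ by the coefficients of a monic irreducible separable polynomial $f$ of degree $n$, and identify $L=K[X]/(f)$ with $K^n$ using the basis $1,X,\dots,X^{n-1}$. Multiplication, trace and norm are given by polynomials in the coordinates and the coefficients of $f$. Since $K$ is henselian, $\cO_L$ is the set of elements whose norm lies in $\cO_K$. So the condition
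\[
\forall c\in\fm_K\ \ \exists x\in\cO_L\quad \Tr_{L/K}x=c
\]
is first order in $f$. Embeddings and automorphisms of such extensions over $K$ are given by matrices of bounded size. Hence it is also first order to say that one extension embeds in another, that two are isomorphic, or that one is Galois with a given finite group. Definition \ref{def:YK} involves only these conditions, for degrees $p$ and $p^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Let $\cI$ be the composition of the interpretations in Lemmas \ref{lem:definable} and \ref{lem:sparse}. Given $X$, let $Y$ be the sparse graph of Lemma \ref{lem:sparse}, and let $K$ and $\Omega$ be given by Theorem \ref{thm:galois} for $\Gamma=\Gamma_Y$. We must show that $Y(K)\cong Y$.

Put $\Delta=\Gal(K^{\rm tame}/K)$. Every finite $p$-group that is a continuous quotient of $\Delta$ is cyclic, because tame inertia has order prime to $p$ and the residue field of $K$ has procyclic absolute Galois group. The special extensions of $K$ correspond to the kernels of the continuous surjections
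\[
\phi:\Gal(\Omega K^{\rm tame}/K)=\Gamma_Y\times\Delta\longrightarrow H,
\]
with $H$ non-abelian of order $p^3$. For such $\phi$, the group $\phi(\Delta)$ is cyclic and commutes with $\phi(\Gamma_Y)$, so it is central in $H$. Therefore $\phi(\Gamma_Y)$ is non-abelian, and so equals $H$. Moreover $\phi(\Delta)\subset[H,H]$, so every character of $H$ pulls back to a character that is trivial on $\Delta$.

It follows that the Galois subextensions of degree $p$ of a special extension lie in $\Omega$ and correspond to the lines of a special plane in $V$. Every special plane occurs, since we may take $\phi$ trivial on $\Delta$. By Corollary \ref{cor:lines}, the vertices of $Y(K)$ correspond to the lines $\langle x_i\rangle$, $i\in I$. By Lemma \ref{lem:planes}, two of them are adjacent exactly when the corresponding vertices of $Y$ are.
\end{proof}

\begin{remark}\label{rem:free}
\rm Take $\mathcal{C}=\mathcal{P}$, or $\mathcal{C}=\mathcal{A}_B$ with $B=F^{\rm tame}$, and let $X$ be infinite. The absolute Galois group of the field $K$ constructed above is a countably based pro-$p$ group. It has cohomological dimension at most one, because $K$ has characteristic $p$ or contains the maximal unramified extension of $F$ \cite[II, \S\S2.2 and 3.3]{Se2}. It is therefore free, and its rank is infinite since it surjects onto $\Gamma_Y$. So, as $X$ ranges over the countably infinite graphs, the residue field, the value group and the absolute Galois group of $K$ stay the same up to isomorphism.
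\end{remark}

\appendix
\section{Differents and wild extensions of local fields}

This appendix collects the classical results used in \S\ref{sec:galois}. We keep the notation $d$ and $e$ of Notation \ref{not:d}.

\begin{lemma}\label{lem:different}
Let $F\subset F'\subset L'$ be finite separable extensions of the local field $F$.
\begin{enumerate}
\item\label{d:tower} If $M'/L'$ is finite and separable, then $d(M'/F')=d(M'/L')+d(L'/F')$.
\item\label{d:base} If $F''/F'$ is finite and separable, then $d(L'F''/F'')\le d(L'/F')$.
\item\label{d:tame} We have $d(L'/F')\ge 1/e(F')-1/e(L')$, with equality if and only if $L'/F'$ is tame.
\item\label{d:trace} The least value of $v$ on $\Tr_{L'/F'}(\cO_{L'})$ is the largest integer multiple of $1/e(F')$ that does not exceed $d(L'/F')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts \eqref{d:tower}, \eqref{d:tame} and \eqref{d:trace} are \cite[III, Propositions 8, 13 and 7]{Se1}, respectively. For \eqref{d:base}, write $\cO_{L'}=\cO_{F'}[x]$, and let $f$ and $g$ be the minimal polynomials of $x$ over $F'$ and $F''$. Then $f=gh$ with $h\in\cO_{F''}[X]$, so $f'(x)=g'(x)h(x)$. By \cite[III, \S6]{Se1},
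\[
d(L'F''/F'')\le v(g'(x))\le v(f'(x))=d(L'/F').\qedhere
\]
\end{proof}

\begin{theorem}[Witt \cite{Wi}]\label{thm:witt}
Let $\kappa$ be a field of characteristic $p$ for which $\kappa/\{y^p-y:y\in\kappa\}$ is infinite; for example, $\kappa=\bF_p((t))$. Then every finite $p$-group is the Galois group of an extension of $\kappa$.
\end{theorem}

\begin{theorem}[Deligne {\cite[Th\'eor\`eme 2.8 and \S3]{De}}]\label{thm:deligne}
Let $F_1,F_2$ be local fields with absolute Galois groups $G_1,G_2$, and let $e\ge2$ be an integer. If the rings $\cO_{F_1}/\fm_{F_1}^e$ and $\cO_{F_2}/\fm_{F_2}^e$ are isomorphic, then there is an isomorphism $G_1/G_1^e\cong G_2/G_2^e$ that preserves the ramification filtrations in the upper numbering. Here $G_i^e$ denotes the upper ramification subgroup of index $e$.
\end{theorem}

Deligne's hypothesis includes a compatible isomorphism of the modules $\fm_{F_i}/\fm_{F_i}^{e+1}$. One obtains it by choosing uniformizers whose classes correspond under the ring isomorphism.

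\end{document}
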